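\documentclass[leqno, 12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,indentfirst}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\vv}{\mathfrak{v}}

\begin{document}

\title{Bounded and Triangularizable Groups of Algebraic Transformations}
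\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an algebraic variety over a field of characteristic zero. A birational transformation of $X$ is called \emph{algebraic} if its powers have bounded degree. We show that a finitely generated group of birational transformations of $X$ has bounded degree whenever each of its elements is algebraic. This answers in every dimension a question of Favre, which was settled for surfaces by Cantat and by Lonjou, Przytycki, and Urech. We then deduce simultaneous triangularization theorems, in the sense of Mesyan, for automorphisms of finitely generated commutative domains. In particular, every group of unipotent automorphisms is triangularizable, which extends Kolchin's theorem from matrices to polynomial maps.

\medskip

\noindent
\emph{Keywords:} simultaneous triangularization, Kolchin's theorem, locally finite automorphism, Cremona group, degree growth, $p$-adic method

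\noindent
\emph{2020 MSC numbers:} 14E07, 15A04 (primary); 14R20, 16S50, 17B66 (secondary)
\end{abstract}

\section{Introduction}

Let $V$ be a vector space over a field $k$. Following Mesyan~\cite{M1,M2}, call a set of linear transformations of $V$ \emph{triangularizable} if $V$ has a well-ordered basis whose initial segments span invariant subspaces. Mesyan~\cite{M2} extended Levitzki's theorem to this setting, by proving that a set is strictly triangularizable exactly when it is topologically nilpotent. That condition involves all infinite products of elements of the set, whereas the theorems of Levitzki~\cite{Levitzki} and Kolchin~\cite{Kolchin} impose a condition on one element at a time. For arbitrary transformations the difference is unavoidable, because of Golod's nil algebras~\cite{Golod}.

In this paper we show that conditions on individual elements do suffice for automorphisms of a finitely generated commutative domain of characteristic zero. Over an algebraically closed field, such an automorphism is triangularizable if and only if its powers have bounded degree. So the problem is to pass from bounds on cyclic subgroups to a bound on the whole group, and in this form it makes sense for birational transformations too.

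Our main result (Theorem~\ref{main}) is that \emph{a finitely generated group of birational transformations of any variety in characteristic zero has bounded degree, provided that each of its cyclic subgroups does}. Such a group therefore lies in an algebraic group acting regularly on some model of the variety. The question was raised by Favre~\cite{Favre} for the plane. Cantat~\cite{Cantat} showed that a counterexample on a surface would preserve a rational fibration, and Lonjou, Przytycki, and Urech~\cite{LPU} completed the case of surfaces. To our knowledge the theorem is new in every dimension greater than two, even for polynomial automorphisms of affine space. We do not treat positive characteristic.

In Section~\ref{tri-sect} we return to triangularization. A finitely generated group of triangularizable automorphisms acts locally finitely, and it is triangularizable exactly when its commutator subgroup is unipotent (Corollary~\ref{finite-cor}). Any group of unipotent automorphisms, finitely generated or not, is triangularizable (Corollary~\ref{kolchin-cor}). This is a group counterpart of the theorems of Skutin~\cite{Skutin} and of Bezushchak, Petravchuk, and Zelmanov~\cite{BPZ} on Lie algebras of locally nilpotent derivations. Finally, over an uncountable field, a connected group of locally finite automorphisms is a directed union of algebraic groups (Corollary~\ref{nested-cor}). This addresses a question of Furter and Kraft~\cite{FK}, which Perepechko and Regeta~\cite{PR} answered for the identity component of the full automorphism group.

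The proof is by induction on dimension. In Section~\ref{log-sect} we attach to each element of the group a rational vector field, its $p$-adic logarithm. We show that no element of the Lie algebra generated by these logarithms has both a zero of order two and a zero with nonnilpotent linear part. With Engel's theorem, this leads to an invariant fibration whose fibers are homogeneous spaces. Section~\ref{hom-sect} reduces such fibrations to semilinear actions, and Section~\ref{lattice-sect} bounds these, using Levitzki's theorem and a second $p$-adic argument. The use of $p$-adic analysis for automorphism groups comes from Bass and Lubotzky~\cite{BL}, Bell~\cite{Bell}, Poonen~\cite{Poonen}, and Cantat and Xie~\cite{CX}. Other sources are credited where they are used.

\section{Preliminaries}

Ground fields have characteristic zero, and varieties are geometrically integral. The letter $K$ denotes the function field of a variety $X$ of dimension $n$ over $k$, and we identify the group of birational transformations of $X$ with $\Aut_k(K)$. All subfields of $K$ are assumed to contain $k$. A subfield is \emph{closed} if it is algebraically closed in $K$.

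\subsection{Triangular Transformations}

A set $\Sigma \subseteq \End_k(V)$ is \emph{strictly triangularizable} if $V$ has a well-ordered basis such that $\Sigma$ maps each basis vector into the span of its predecessors. It is \emph{topologically nilpotent} if for all $v \in V$ and $T_1, T_2, \ldots \in \Sigma$ some $T_j \cdots T_1(v)$ is zero. It is \emph{locally finite} if each vector lies in a finite-dimensional invariant subspace. A transformation $g$ is \emph{unipotent} if $\{g-1\}$ is topologically nilpotent.

\begin{theorem}[Mesyan~\cite{M1,M2}] \label{mesyan}
A subset of $\, \End_k(V)$ is strictly triangularizable if and only if it is topologically nilpotent. If $k$ is algebraically closed, then a single transformation is triangularizable if and only if it is locally finite.
\end{theorem}

\subsection{Bounded Groups}

\begin{definition}
A subset of $K$ is \emph{bounded} if it is contained in $\{a/b \mid a, b \in W, \ b \neq 0\}$ for some finite-dimensional $k$-subspace $W \subseteq K$. A subgroup of $\, \Aut_k(K)$ is \emph{bounded} if each of its orbits in $K$ is bounded. An element is \emph{algebraic} if the cyclic group that it generates is bounded.
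\end{definition}

These are the usual notions. On a normal projective model, a subset of $K$ is bounded if and only if the polar divisors of its elements have bounded degree, and a group is bounded if and only if the graphs of its elements have bounded degree. In particular, boundedness is unaffected by extending $k$. Sums, products, and quotients of bounded sets are bounded, so a group is bounded once the orbits of a set of generators of $K$ are. A group with a bounded subgroup of finite index is bounded.

\begin{lemma} \label{subfield}
Let $L$ be a subfield of $K$ invariant under $\Gamma \subseteq \Aut_k(K)$. If $\, \Gamma$ is bounded on $K$, then it is bounded on $L$. The converse holds if $K$ is algebraic over $L$.
\end{lemma}

\begin{proof}
Given $W$, let $\lambda_1, \dots, \lambda_d$ be coordinates on the $L$-space $LW$. If $a, b \in W$ and $a/b \in L$, then $a/b = \lambda_i(a)/\lambda_i(b)$ for some $i$. This proves the first claim. For the second, note that the polar divisor of a root of a monic polynomial is at most the sum of the polar divisors of the coefficients.
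\end{proof}

We shall use the regularization theorem of Weil, together with Rosenlicht's theorem on rational quotients.

\begin{theorem}[see \cite{Weil, Rosenlicht, HZ, Brion}] \label{weil}
Every bounded subgroup of $\, \Aut_k(K)$ is Zariski dense in an algebraic $k$-group $G$ that acts faithfully and regularly on a model of $K$. This group, called its \emph{closure}, is unique. If $G$ is connected, then the model can be taken to be normal and projective, the subfield $L = K^G$ is closed, and $K$ is the function field of a homogeneous space of $G_L$.
\end{theorem}

For algebraic $g$ we denote the closure of $\langle g \rangle$ by $A_g$, and its identity component by $A_g^\circ$.

\subsection{Models over the $p$-adic Integers}

By Lech's theorem~\cite{Lech, Bell}, a finitely generated domain of characteristic zero embeds in $\Z_p$ for infinitely many primes $p$. Spreading out a variety, a smooth point, and finitely many birational maps over such a domain gives the following.

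\begin{lemma} \label{model}
Let $\Gamma \subseteq \Aut_k(K)$ have a finite symmetric generating set $S$. After changing the ground field, we may assume that $k = \Q_p$ with $p$ odd, and that $X$ is the generic fiber of a smooth affine $\Z_p$-scheme $\X$ with geometrically integral fibers and a $\Z_p$-point. We may also assume that each $s \in S$ is an isomorphism between open subschemes of $\X$ that meet the special fiber.
\end{lemma}

Let $g$ be an automorphism of a non-archimedean Banach $\Q_p$-algebra, where $p$ is odd and $\|g-1\| \leq 1/p$. We recall that $\log g$ is then a derivation of norm at most $1/p$, and that $g^j = \exp(j \log g)$ for all $j \in \Z$ (compare~\cite{Poonen}). In particular, if $g$ has finite order, then $g=1$.

\section{Invariant Lattices} \label{lattice-sect}

This section treats groups that act linearly on the fibers of a fibration with bounded base. As in~\cite{LPU}, we work with one orbit of divisors of the base at a time. We first check that Levitzki's theorem survives for semilinear maps, where the field automorphism may depend on the map.

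\begin{lemma} \label{levitzki}
In a semigroup $\Sigma$ of nilpotent semilinear transformations of a $d$-dimensional vector space $V \neq 0$, every product of $d$ elements is zero.
\end{lemma}

\begin{proof}
By induction on $d$, we may assume that there is no proper nonzero invariant subspace. Suppose that $T \in \Sigma$ is nonzero. Then $T(V) \cup \Sigma T(V)$ spans $V$. Hence the images of $T(V)$ under the semigroup $\{T\} \cup T\Sigma$ span $T(V)$. But $0 < \dim T(V) < d$, so this semigroup acts nilpotently on $T(V)$, a contradiction.
\end{proof}

The next lemma handles invariant divisors. For linear actions, see Parreau~\cite{Parreau}.

\begin{lemma} \label{local}
Let a finitely generated group $\Gamma$ act isometrically on a discretely valued field $L$, and semilinearly on $V = L^d$. If each element of $\, \Gamma$ preserves a lattice over the valuation ring, then so does $\Gamma$.
\end{lemma}

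\begin{proof}
Normalize the value group to be $e^\Z$, and let $S$ be a finite symmetric generating set containing $1$. Consider the norms $\|\sum c_iv_i\| = \max_i |c_i|\rho_i$, where $(v_i)$ is a basis and $\rho_i > 0$. Every non-archimedean norm equivalent to one of these is again of this form, since its balls form a periodic chain of lattices, and such a chain has an adapted basis.

Fix a basis, and let $m_{ij}$ be the largest absolute value of the $(i,j)$ entry of an element of $S$. Then $\max_{s \in S}\|s\| = \max_{i,j} m_{ij}\rho_i/\rho_j$. The minimum of this quantity over the $\rho_i$ exists, and equals the largest geometric mean of the $m_{ij}$ along a cycle of length at most $d$. It is at least $1$ and lies in $e^{\Z/d!}$. Thus, letting the basis vary, we can choose a norm that minimizes $\mu = \max_{s \in S}\|s\|$. If $\mu = 1$, then its unit ball is the desired lattice.

Suppose that $\mu > 1$. The graded module $\bigoplus_{r>0} V_{\leq r}/V_{<r}$ is free of rank $d$ over the graded ring of $L$, which is a domain. Each $s \in S$ induces a semilinear map $\bar s$ on it that sends degree $r$ to degree $\mu r$. A product of $j$ such maps is zero exactly when the corresponding word has norm less than $\mu^j$. The powers of each word have bounded norm, so the $\bar s$ generate a nil semigroup. Applying Lemma~\ref{levitzki} over the fraction field, we find $\nu < \mu$ such that all words of length $d$ have norm at most $\nu^d$. Put
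$$\|v\|' = \max\{\nu^{-j}\|w(v)\| \mid 0 \leq j < d, \ w \text{ a word of length } j\}.$$
Then $\|s\|' \leq \nu$ for all $s \in S$, contrary to the choice of $\mu$.
\end{proof}

The following lemma handles infinite orbits of divisors.

\begin{lemma} \label{global}
Let $\mathcal{E} \to \Omega$ be an equivariant map of $\, \Gamma$-sets with a distinguished section. Call a section \emph{admissible} if it differs from the distinguished one at only finitely many points. Suppose that the following conditions hold.
\begin{enumerate}
\item[$($a$)$] $\Gamma$ maps onto a dense subgroup of a compact $p$-adic Lie group $\Pi$, and $\Omega$ is an infinite $\Gamma$-orbit in $\Pi/\Pi_0$, for some closed subgroup $\Pi_0$.
\item[$($b$)$] Each $g \in \Gamma$ fixes an admissible section $\sigma_g$.
\end{enumerate}
Then $\Gamma$ fixes an admissible section.
\end{lemma}

\begin{proof}
For $\gamma \in \Gamma$ and admissible $\sigma$, let $F(\gamma, \sigma)$ be the finite set on which $\gamma\sigma$ and $\sigma$ differ. We first note that
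\begin{equation} \label{return}
\text{each } Z \in F(\gamma,\sigma) \text{ satisfies } \gamma^mZ \in F(\gamma,\sigma) \text{ for some } m \neq 0.
\end{equation}
Otherwise the $\gamma$-orbit of $Z$ is infinite, and $\sigma(\gamma^mZ) = \gamma(\sigma(\gamma^{m-1}Z))$ for all $m \neq 0$. Since $\sigma$ agrees with $\sigma_\gamma$ near both ends of the orbit, it agrees with $\sigma_\gamma$ on the whole orbit. This contradicts $Z \in F(\gamma,\sigma)$.

For $g \in \Gamma$ there is $\xi_g \in \Lie(\Pi)$ such that $g^N$ maps to $\exp(N\xi_g)$ for all sufficiently divisible $N$. View $\xi_g$ as a vector field on $\Pi/\Pi_0$. We claim that if $\xi_g(Z)$ and $\xi_h(Z)$ are nonzero, then $\sigma_g(Z) = \sigma_h(Z)$, for any choice of these two sections.

Replacing $g$ and $h$ by powers, assume that they map to $\exp\xi_g$ and $\exp\xi_h$. Choose integers $\alpha \neq 0$ and $\beta$ such that $\xi = \alpha\xi_h + \beta\xi_g$ satisfies
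\begin{equation} \label{choice}
\xi(Z) \neq 0 \quad \text{and} \quad \alpha\xi_h(Z) \notin \Z_p\,\xi(Z).
\end{equation}
If the two tangent vectors are independent, take $\alpha = \beta = 1$. If $\xi_g(Z) = c\,\xi_h(Z)$, choose $\alpha, \beta$ with $0 < |\alpha + c\beta| < |\alpha|$.

Let $B$ be the finite set on which $\sigma_g$ and $\sigma_h$ differ, and suppose that $Z \in B$. For large $j$, put $a = p^j\alpha$ and $\gamma = h^ag^{p^j\beta}$. Since $\gamma\sigma_g = h^a\sigma_g$, the set $F(\gamma,\sigma_g)$ is contained in $B \cup h^aB$. It contains $Z$, because $h^{-a}Z \notin B$. In a chart centered at $Z$ we have, as $j \to \infty$ and uniformly in $m \in \Z$,
$$\gamma^mZ = mp^j(\xi(Z) + o(1)), \qquad h^aZ = p^j(\alpha\xi_h(Z) + o(1)).$$
By~\eqref{choice}, for large $j$ no $\gamma^mZ$ with $m \neq 0$ equals $Z$ or $h^aZ$. The other points of $B \cup h^aB$ stay away from $Z$. This contradicts~\eqref{return} and proves the claim.

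By density, finitely many $\xi_{g_1}, \dots, \xi_{g_r}$ span $\Lie(\Pi)$. The compact manifold $\Pi/\Pi_0$ is infinite, so it has positive dimension, and these vector fields have no common zero. Define $\sigma(Z) = \sigma_g(Z)$ for any $g$ with $\xi_g(Z) \neq 0$. This section is $\Gamma$-invariant, since the definition is compatible with conjugation. It is admissible, since at each point it agrees with one of $\sigma_{g_1}, \dots, \sigma_{g_r}$.
\end{proof}

Let $L$ be a closed $\Gamma$-invariant subfield of $K$. An \emph{invariant linear system} over $L$ is a finite-dimensional $L$-subspace $V \subseteq K$, containing $1$, such that for each $g \in \Gamma$ we have $c_g \cdot g(V) = V$ for some $c_g \in K^*$.

\begin{proposition} \label{linear}
Let $k$ be algebraically closed, $\Gamma \subseteq \Aut_k(K)$ a finitely generated group of algebraic elements, and $L$ a closed invariant subfield on which $\Gamma$ is bounded. If $V$ is an invariant linear system over $L$, then $\Gamma$ is bounded on $L(V)$.
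\end{proposition}

\begin{proof}
Let $f_0 = 1, f_1, \dots, f_m$ be a basis of $V$, and write $c_g\, g(f_i) = \sum_j b_{ji}f_j$. The matrix $b = b(g)$ solves the $L$-linear system
$$g(f_i)\sum_j b_{j0}f_j = \sum_j b_{ji}f_j \qquad (0 \leq i \leq m).$$
An element of $K$ that multiplies $V$ into itself is algebraic over $L$, and so lies in $L$. Hence the solution is unique up to a scalar. If $g$ ranges over a cyclic subgroup, then, after clearing denominators and taking coordinates over $L$, the coefficients of the system form a bounded set. By Cramer's rule, the $b(g)$ can then be normalized to have bounded entries.

Conjugation by $v \mapsto c_g\, g(v)$ defines a semilinear action of $\Gamma$ on $\End_L(V) = L^d$. The entries of its matrix $a(g)$ are the products of an entry of $b(g)$ and an entry of $b(g)^{-1}$. So they are bounded on each cyclic subgroup. It suffices to bound them on $\Gamma$, since that bounds the ratios of the entries of $b(g)$, and hence the $g(f_i)$.

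Passing to a subgroup of finite index, assume that the closure $H$ of $\Gamma|_L$ is connected. Let it act on a normal projective model $Y$ of $L$. A \emph{section} will be a choice of an $\OO_{Y,Z}$-lattice in $L^d$ for each prime divisor $Z$ of $Y$, the distinguished one being $\sigma(Z) = \OO_{Y,Z}^d$. Thus $(g\sigma)(Z) = a(g)\OO_{Y,Z}^d$.

Each $g \in \Gamma$ fixes an admissible section. Indeed, $\sigma$ is already $g$-invariant on all but finitely many $g$-orbits of divisors. On a remaining finite orbit, use $\sum_{j \in \Z}g^j\sigma$, which is a lattice because the $a(g^j)$ have bounded poles. On an infinite orbit, $\sigma$ agrees with $g$-invariant sections $\sigma^-$ and $\sigma^+$ near the two ends. If these were different, then $g^j\sigma$ would differ from $\sigma$ at $j - O(1)$ or more divisors, contrary to the boundedness of $a(g^j)$ and its inverse. So we may use $\sigma^- = \sigma^+$.

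Since $\Gamma$ is finitely generated, $\sigma$ is $\Gamma$-invariant on all but finitely many $\Gamma$-orbits. A finite orbit is a single divisor, since $H$ is connected, and Lemma~\ref{local} applies to it. For the infinite orbit of a divisor $Z$, spread out $H$, the stabilizer $H_Z$, and the generators of $\Gamma|_L$ over a finitely generated domain, and embed it in some $\Z_p$. The closure $\Pi$ of $\Gamma|_L$ in $H(\Z_p)$ is a compact $p$-adic Lie group, and Lemma~\ref{global} applies with $\Pi_0 = \Pi \cap H_Z(\Q_p)$.

We obtain an admissible $\Gamma$-invariant section $\tau$. Choose an effective divisor $E$ with $\OO(-E)\sigma \subseteq \tau \subseteq \OO(E)\sigma$. Then $g\sigma \subseteq \OO(E + gE)\sigma$ for all $g \in \Gamma$. As $H$ is connected, $\deg(gE) = \deg(E)$. So the entries of all the $a(g)$ have polar divisors of degree at most $2\deg(E)$.
\end{proof}

\section{Homogeneous Fibers} \label{hom-sect}

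In this section $k$ is algebraically closed. We shall use the following hypothesis, whose last clause will be supplied by induction on dimension.
\begin{enumerate}
\item[(H)] $\Gamma \subseteq \Aut_k(K)$ is finitely generated, consists of algebraic elements, and is bounded on every proper closed invariant subfield of $K$.
\end{enumerate}

A \emph{homogeneous structure} for $\Gamma$ is a triple $(L,U,G)$, where $L$ is a proper closed invariant subfield, $U$ is an $L$-variety with function field $K$, and $G$ is a connected algebraic $L$-group that acts faithfully and transitively on $U$ and is normalized by $\Gamma$. The last condition means that each $g \in \Gamma$ induces a semilinear automorphism of $G$ compatible with the action. The domain of definition of $g$ is then $G$-stable, so $\Gamma$ acts biregularly on the scheme $U$.

\begin{proposition} \label{homogeneous}
If $\, \Gamma$ satisfies {\rm (H)} and has a homogeneous structure, then $\Gamma$ is bounded.
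\end{proposition}

\begin{proof}
Choose $(L,U,G)$ with $r = \dim U$ minimal, and then with $\dim G$ minimal. Suppose that $F \supseteq L$ is a proper closed subfield invariant under both $\Gamma$ and $G$. It corresponds to an equivariant map of $U$ onto a homogeneous space. The generic fiber of this map, together with the identity component of its stabilizer (modulo the kernel of the action), is again a homogeneous structure. Hence $F = L$.

In particular, every nontrivial connected normal subgroup of $G$ that is normalized by $\Gamma$ is transitive, and so equals $G$. Apply this to the largest connected affine subgroup, the center of its unipotent radical, and its radical. We find that $G$ is a vector group, a semisimple group, a torus, or an abelian variety. By Proposition~\ref{linear} and Lemma~\ref{subfield}, it is enough to find an invariant linear system $V$ with $K$ algebraic over $L(V)$.

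If $G$ is a vector group, then $U$ is an affine space, and we let $V$ consist of the affine-linear functions.

Suppose that $G$ is semisimple. The $r$-fold exterior products of vector fields in $\Lie(G)$, divided by a nonzero one among them, span an invariant linear system $V_0$. The field $L(V_0)$ is $G$-invariant. So either $K$ is algebraic over it, and we are done, or $V_0 = L$. In the latter case $\dim G = r$, by Cramer's rule, and hence $U$ is affine. For each $N$, the sum of the simple $G$-submodules of $L[U]$ of dimension at most $N$ is finite-dimensional and $\Gamma$-invariant. For large $N$ it generates $K$.

Suppose that $G$ is a torus, with splitting field $L'$. Replace $K$ by $K \otimes_L L'$, replace $L$ by $L'$, and replace $\Gamma$ by the group of all extensions of its elements that preserve $L'$. The hypotheses of Proposition~\ref{linear} still hold, by Lemma~\ref{subfield}. Now $U$ is a split torus, and $\Gamma$ acts on $L[U]^*/L^* \cong \Z^r$. A bounded set of units meets only finitely many classes. So the image of $\Gamma$ in $\mathrm{GL}_r(\Z)$ is periodic, and hence finite. Let $V$ be spanned by the units whose classes lie in a finite invariant generating set containing $0$.

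Finally, suppose that $G$ is an abelian variety. Choose a smooth projective model $X$ of $K$ on which $L$ defines a fibration with generic fiber $U$. Let $\alpha : X \to A$ be the Albanese map, and $F$ the function field of $\alpha(X)$. We use two standard facts: effective divisors of bounded degree represent finitely many N\'eron--Severi classes, and a periodic group of automorphisms of a finitely generated abelian group is finite. Since $\Gamma$ acts biregularly on the normalization of $\alpha(X)$, these facts give an invariant ample class there. So $\Gamma$ is bounded on $F$, and hence on $LF$.

The morphism $U \to A_L$ is equivariant for a homomorphism $G \to A_L$. Therefore $LF$ is $G$-invariant. If $K$ is algebraic over $LF$, then we are done. Otherwise $F \subseteq L$, so $\Pic^0(X) = \alpha^*\Pic^0(A)$ restricts trivially to $U$. Thus $\Pic(U)$ is a quotient of $\NS(X)$. Pulling back very ample divisors by powers of an element of $\Gamma$, and using the same two facts, we see that $\Gamma$ has finite image in $\Aut(\Pic(U))$. Hence $U$ has a very ample line bundle whose class is invariant. Its sections, divided by a nonzero one, form the required system.
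\end{proof}

To construct homogeneous structures we need algebraic families. A \emph{family} is an irreducible variety $\F$ with a birational self-map of $\F \times X$ over $\F$, which is an isomorphism between open sets that surject onto $\F$. Its $k$-points give birational maps of $X$, called its \emph{members}. A tangent vector to $\F$ at a member $w$ gives a rational vector field $w^{-1}\dot w$, its \emph{velocity}.

Take $X$ projective. Over a dense open subset of $\F$, the graphs of the members define a morphism to the Hilbert scheme of $X \times X$. Let $B_\F$ be the closure of its image, and call $\dim B_\F$ the \emph{rank} of $\F$. The differential of this morphism kills each tangent vector of velocity zero, since the normal sheaf of an integral subscheme is torsion-free. So, by generic smoothness, if all velocities lie in a space of dimension $d$, then the rank is at most $d$. The next lemma is a version of a theorem of Ramanujam~\cite{Ramanujam}; see also~\cite{RUS}.

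\begin{lemma} \label{families}
Consider a collection of families of bounded rank, such that the members of any two are among the members of a third. Then the members of all these families have bounded degree.
\end{lemma}

\begin{proof}
The subschemes in $B_\F$ have a common degree $\delta_\F$. By specialization along a curve, the graph of every member of $\F$ is a component of one of them, and so has degree at most $\delta_\F$. Let $\F$ have maximal rank, and let its members be members of $\F'$. A general $b \in B_\F$ is then a component of some $b' \in B_{\F'}$, and each $b'$ has finitely many components. Since $\dim B_{\F'} \leq \dim B_\F$, a general $b'$ arises in this way. A general $b'$ is integral, so $b = b'$ and $\delta_{\F'} = \delta_\F$.
\end{proof}

\begin{proposition} \label{integration}
Let $\Gamma$ satisfy {\rm (H)} and contain an element of infinite order. Suppose that there is a nonzero $\Gamma$-invariant space $\mathfrak{a}$ of $k$-derivations of $K$, with field of constants $L$, such that $\vv = L\mathfrak{a}$ is finite-dimensional over $L$. Then $\Gamma$ is bounded.
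\end{proposition}

\begin{proof}
The field $L$ is proper, closed, and invariant. It suffices to find an infinite group normalized by $\Gamma$ that either fixes $L$ and is bounded over the ground field $L$, or is bounded over $k$. For, by Theorem~\ref{weil}, the identity component of its closure then yields a homogeneous structure, and Proposition~\ref{homogeneous} applies. We note that, for a family of maps preserving $L$, normalizing $\vv$ is a Zariski closed condition, since linear dependence over $L$ is expressed by the vanishing of Wronskians.

Let $\Delta$ be the union of the families that contain the identity and whose members fix $L$ pointwise and normalize $\vv$. This is a group normalized by $\Gamma$. Put $K' = K \otimes_L \overline{L}$, and let $\n$ be the normalizer of $\vv' = \vv \otimes_L \overline{L}$ among the $\overline{L}$-derivations of $K'$. The constants of $\vv'$ are $\overline{L}$. Applying $\vv'$ to a shortest $K'$-linear relation shows that derivations commuting with $\vv'$ are dependent over $\overline{L}$ whenever they are dependent over $K'$. So the centralizer of $\vv'$ has dimension at most $n$, and $\dim \n \leq n + (\dim_L\vv)^2$.

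Each family defining $\Delta$ gives, by base change, a family of birational maps of $K'$ over $\overline{L}$. Its members normalize $\vv'$, by density, so its velocities lie in $\n$. By Lemma~\ref{families}, $\Delta$ is bounded over $L$. If $\Delta$ is nontrivial, then it contains a nonconstant family, and so is infinite, as required.

Suppose that $\Delta$ is trivial, and let $H$ be the closure of $\Gamma|_L$. For $g \in \Gamma$, the closure of $\langle g \rangle$ in $A_g \times H$ is the graph of a homomorphism $A_g \to H$, through which $A_g$ acts on $L$. Also $A_g$ normalizes $\vv$. So each product family $\F = A_{g_1}^\circ \times \dots \times A_{g_m}^\circ$ has a morphism to $H$. If $\F_1$ is an irreducible component of a fiber and $w$ is a member of $\F_1$, then $w^{-1}\F_1$ lies in $\Delta$. Thus $\F_1$ is constant, and $\F$ has rank at most $\dim H$. By Lemma~\ref{families}, the group generated by all the $A_g^\circ$ is bounded over $k$. It is normalized by $\Gamma$, and it is infinite because $\Gamma$ is not periodic.
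\end{proof}

\section{Logarithms} \label{log-sect}

Our next goal is to produce the space $\mathfrak{a}$. Throughout this section $\Gamma$ is a finitely generated group of algebraic elements, and we are in the situation of Lemma~\ref{model}. Derivations are $\Q_p$-linear, and absolute values on $K$ extend that of $\Q_p$.

Call an absolute value \emph{tame} if every derivation of $K$ has finite operator norm with respect to it. The special fiber of $\X$ defines a $\Gamma$-invariant absolute value $|\cdot|_0$, with value group $p^\Z$ and finitely generated residue field. It is tame, since $\X$ is smooth. Recall that all absolute values induce the same topology on a finite-dimensional subspace of $K$.

For a derivation $D$ write $e^{tD}f = \sum_j t^jD^j(f)/j!$. We say that $D$ is \emph{algebraic} if for each $f \in K$ there are a finite-dimensional subspace $W \subseteq K$ and $P, Q \in W[[t]]$ such that
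\begin{equation} \label{flow}
P \neq 0 \quad \text{and} \quad P \cdot e^{tD}f = Q.
\end{equation}
Scalar multiples of algebraic derivations are algebraic.

\begin{lemma} \label{logs}
\
\begin{enumerate}
\item[$(1)$] If $D$ is algebraic and $\|D\| \leq 1/p$ for some absolute value, then $P$ and $Q$ in~\eqref{flow} can be chosen with coefficients tending to zero.
\item[$(2)$] For each $g \in \Gamma$ there is an algebraic derivation $D_g$ of $K$ such that, for each tame absolute value, $g^N = \exp(ND_g)$ for all sufficiently divisible $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widehat{K}$ be a completion of $K$, and $D$ a derivation of $\widehat{K}$ with $\|D\| \leq 1/p$. Let $f \in K$, and let $w_1, \dots, w_d$ be a basis of a subspace $W \subseteq K$. The coefficients of the $2d$ series $w_i$ and $w_ie^{tD}f$ tend to zero. Apply all continuous linear functionals $\widehat{K} \to \Q_p$ to these series, coefficient by coefficient. We obtain a matrix $M$ with $2d$ columns over the Tate algebra $\Q_p\langle t \rangle$. The functionals separate points, by the Hahn--Banach theorem over $\Q_p$. So nonzero vectors in the kernel of $M$ correspond to relations~\eqref{flow}; here $P \neq 0$ is automatic, since the $w_i$ are independent.

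(1) If $M$ has a nonzero kernel over $\Q_p[[t]]$, then its rank is less than $2d$. So it has a nonzero kernel over $\Q_p\langle t \rangle$.

(2) Let $|f|_0 \leq 1$. Write $g^j(f) = a_j/b_j$, with $a_j, b_j$ in a fixed finite-dimensional space $W$ and $|b_j|_0 = 1$. The unit ball of $W$ has finite image in the residue field, so the $g^j(f)$ have finitely many residues. Hence some power $h = g^e$ acts trivially on the residue field, and $\|h-1\|_0 \leq 1/p$. Let $D = \log h$, a derivation of the completion.

Given $f \in K$, choose $W$ bounding its $h$-orbit. Then $M$ has rank less than $2d$ at every integer $t$. Its $2d \times 2d$ minors vanish on $\Z$, and therefore vanish identically. So~\eqref{flow} holds with $P, Q \in W \otimes \Q_p\langle t \rangle$. In particular $e^{tD}f \in K[[t]]$. Thus $D$ restricts to an algebraic derivation of $K$.

Now take any tame absolute value, and let $N \neq 0$ be an integer close to $0$ in $\Z_p$. Then $P(N) \neq 0$, and $\exp(ND)$ converges. Evaluating~\eqref{flow} at $N$ in both completions gives $\exp(ND)f = Q(N)/P(N) = h^N(f)$. This holds simultaneously for finitely many generators $f$ of $K$, and hence on all of $K$. So we may take $D_g = D/e$.
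\end{proof}

We have $D_{hgh^{-1}} = hD_gh^{-1}$, and $D_g \neq 0$ if $g$ has infinite order. Let $\m$ be the Lie algebra over $\Q_p$ generated by the $D_g$. It is $\Gamma$-invariant and has countable dimension.

\begin{lemma} \label{density}
Let $D \in \m$, and fix finitely many tame absolute values. Then there are $\gamma_j \in \Gamma$ such that both $p^{-j}(\gamma_j - 1)$ and the algebraic derivations $p^{-j}D_{\gamma_j}$ converge to $D$ in each of the corresponding operator norms.
\end{lemma}

\begin{proof}
Consider the derivations that are limits of sequences $p^{-j}(\gamma_j - 1)$. They include $ND_g$ for suitable $N \neq 0$, by taking $\gamma_j = g^{Np^j}$. They form a Lie algebra over $\Q_p$. Indeed, sums come from $\gamma_j\gamma_j'$, and brackets from the commutators $[\gamma_{\lfloor j/2 \rfloor}, \gamma'_{\lceil j/2 \rceil}]$. Multiplication by $c \in \Z_p$ comes from $\gamma_j^{c_j}$ with integers $c_j \to c$, and division by $p$ from $\gamma_{j-1}$. Finally, once $\|\gamma_j - 1\| \leq 1/p$, Lemma~\ref{logs} gives $D_{\gamma_j} = \log\gamma_j = (\gamma_j - 1) + O(\|\gamma_j - 1\|^2)$.
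\end{proof}

The elements of $\m$ are not known at this point to be algebraic. However, the following consequence of being algebraic passes to limits.

\begin{lemma} \label{zeros}
Let $D \in \m$ be regular at $x, y \in X(\Q_p)$. If $D$ vanishes at $x$ and vanishes to order at least two at $y$, then the linear part of $D$ at $x$ is nilpotent.
\end{lemma}

\begin{proof}
Let $T$ be the span of a system of local parameters at $x$, and let $A \in \End(T)$ be the linear part of $D$. Suppose that $A$ is not nilpotent. After scaling $D$, the largest absolute value $r$ of an eigenvalue of $A$ is at least $1$. Since the field is non-archimedean, the numbers $r^{-j}\|A^j\|$ are bounded. Replacing a given norm on $T$ by $\sup_j r^{-j}\|A^ju\|$, we may assume that $\|A^j\| = r^j$ for all $j$. Choose an orthogonal basis $u_1, \dots, u_n$ of $T$. Each sequence $r^{-j}\|A^ju_i\|$ is nonincreasing. So one basis vector $f$ satisfies $\|A^jf\| = r^j\|f\|$ for all $j$.

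For small $\varepsilon > 0$, define
$$\Big|\sum_\alpha c_\alpha u^\alpha\Big|_x = \max_\alpha |c_\alpha| \prod_i (\varepsilon\|u_i\|)^{\alpha_i}$$
on the Taylor series of the regular functions on a small affine neighborhood of $x$. This extends to an absolute value on $K$. It is tame, since $\|\partial/\partial u_i\|_x \leq 1/|u_i|_x$. The derivation $D_0 = \sum_i A(u_i)\,\partial/\partial u_i$ has norm $r$, and $\|D - D_0\|_x = O(\varepsilon)$. Fix $\varepsilon$ such that $\|D - D_0\|_x < r$. The same construction at $y$ gives a tame absolute value with $\|D\|_y \leq 1/p$.

By Lemma~\ref{density}, there is an algebraic derivation $D'$ with $\|D' - D_0\|_x < r$ and $\|D'\|_y \leq 1/p$. The first inequality gives $|D'^j(f)|_x = r^j|f|_x$ for all $j$. By the second inequality and Lemma~\ref{logs}(1), we have $P \cdot e^{tD'}f = Q$, where $P \neq 0$ and the coefficients $P_i, Q_i$ tend to zero in a finite-dimensional subspace of $K$. In particular, they are bounded for $|\cdot|_x$.

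Let $P_e$ be the first nonzero coefficient of $P$, and put $j = p^s$. Then
$$Q_{j+e} = P_e\frac{D'^j(f)}{j!} + \sum_{i<j}P_{j+e-i}\frac{D'^i(f)}{i!}.$$
The first term has absolute value $|P_ef|_x\, r^j/|j!|$. Each other term has absolute value at most $Cr^j/|(j-1)!| = Cp^{-s}r^j/|j!|$, with $C$ independent of $s$. So the first term dominates for large $s$, and $|Q_{j+e}|_x \to \infty$, a contradiction.
\end{proof}

\begin{proposition} \label{lie}
If $\, \Gamma$ satisfies {\rm (H)} and contains an element of infinite order, then $\m$ has a nonzero $\Gamma$-invariant subspace $\mathfrak{a}$ that spans a finite-dimensional space over its field of constants.
\end{proposition}

\begin{proof}
Let $L = \Q_p(z_1, \dots, z_m)$ be a maximal proper closed invariant subfield, and put $\m_0 = \{D \in \m \mid D(L) = 0\}$.

Suppose first that $\m_0 = 0$. For each $i$, the elements $p^{-j}(\gamma(z_i) - z_i)$, with $\gamma \in \Gamma$, lie in one set $\{a/b \mid a, b \in W\}$. This set is closed for $|\cdot|_0$, since $W$ is locally compact. By Lemma~\ref{density}, the vector space $\m(z_i)$ is bounded. A bounded vector space of functions is finite-dimensional, because the polar divisor of a general linear combination is the supremum of the polar divisors of its terms. Since $D \in \m$ is determined by the $D(z_i)$, the space $\m$ is finite-dimensional. It is nonzero, so we may take $\mathfrak{a} = \m$.

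Now suppose that $\m_0 \neq 0$. Its field of constants is $L$, by maximality. For a subspace $\n \subseteq \m_0$, consider all relations $D = \sum_i c_iD_i$, where $D, D_i \in \n$, $c_i \in K$, and the $D_i$ are independent over $K$. Let $C(\n)$ be the smallest closed subfield containing $L$ and all these $c_i$. The subspaces of finite codimension are closed under finite intersections and are permuted by $\Gamma$. So their fields $C(\n)$ have a least member $C$, which is $\Gamma$-invariant. Thus $C = L$ or $C = K$. If $C = L$, then $\dim_L L\n \leq n$ for some $\n$ of finite codimension, and we may take $\mathfrak{a} = \m_0$.

It remains to exclude $C = K$. By Baire's theorem, all elements of $\m_0$ are regular at some $y \in X(\Q_p)$. Let $\n$ be the subalgebra of those that vanish to order at least two at $y$. It has finite codimension, so $C(\n) = K$. Choose $D_1, \dots, D_s \in \n$ forming a basis of $K\n$; here $s \geq 1$. There are finitely many $E_l = \sum_i c_{li}D_i \in \n$ such that $K$ is algebraic over the field generated by the $c_{li}$ and the $z_j$. Using Baire's theorem again, choose $x \in X(\Q_p)$ at which these functions and all elements of $\n$ are regular, the $D_i(x)$ are independent, and the $dc_{li}$ and $dz_j$ span the cotangent space.

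The elements of $\n$ that vanish at $x$ form a Lie algebra. By Lemma~\ref{zeros}, it acts on the tangent space at $x$ by nilpotent transformations. It preserves the common kernel of the $dz_j$, which contains $D_1(x) \neq 0$. By Engel's theorem, it annihilates a nonzero vector $v$ in this kernel. Now $E_l - \sum_i c_{li}(x)D_i$ belongs to this Lie algebra, and its linear part sends $v$ to $\sum_i dc_{li}(v)D_i(x)$. Hence all the $dc_{li}$ and $dz_j$ vanish on $v$, a contradiction.
\end{proof}

\section{Groups of Algebraic Transformations}

Logarithms give no information about elements of finite order, so one more case is needed. For it we count points over finite fields, as in Cornulier's proof that Cremona groups are sofic~\cite{Cornulier}.

\begin{lemma} \label{periodic}
A finitely generated periodic subgroup $\Gamma$ of $\, \Aut_k(K)$ is finite.
\end{lemma}

\begin{proof}
Assume that $n \geq 1$, and use Lemma~\ref{model}. By the Lang--Weil estimates, there is $C$ such that $q^n/2 \leq |\X(\FF_q)| \leq Cq^n$ for all large powers $q$ of $p$, and such that the open set on which a given $s \in S$ is an isomorphism omits at most $Cq^{n-1}$ of these points. Say that a word in $S$ is \emph{defined} at a point if its letters can be applied in turn within these open sets. The letters act injectively, so a word of length at most $r$ is undefined at no more than $Crq^{n-1}$ points.

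For large $r$, choose $q$ with $4Cr \leq q < 4Cpr$, and represent each element of the ball $B_r \subseteq \Gamma$ by a word of length at most $r$. Each of these words is defined on at least half of $\X(\FF_q)$. So at least $|B_r|/2$ of them are defined at a common point $x$. Lift $x$ to a point $\tilde x$ over the unramified extension $\Z_q$ of $\Z_p$.

Suppose that two of these elements, $g$ and $h$, agree at $\tilde x$ modulo $p^2$ and have the same differential at $x$ on the special fiber. In coordinates $u = pv$ centered at $\tilde x$, the map $h^{-1}g$ is an automorphism of the Tate algebra $\Z_q\langle v_1, \dots, v_n \rangle$ congruent to the identity modulo $p$. It has finite order, so $g = h$. Therefore
$$|B_r| \leq 2Cq^n \cdot q^n \cdot q^{n^2} = O(r^{n^2+2n}).$$
By Gromov's theorem on groups of polynomial growth~\cite{Gromov}, $\Gamma$ is virtually nilpotent. Being finitely generated and periodic, it is finite.
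\end{proof}

We can now prove our main result.

\begin{theorem} \label{main}
Let $X$ be a variety over a field of characteristic zero, and $\Gamma$ a finitely generated group of birational transformations of $X$. Then the following are equivalent.
\begin{enumerate}
\item[$(1)$] Every element of $\, \Gamma$ is algebraic.
\item[$(2)$] $\Gamma$ is bounded.
\item[$(3)$] $\Gamma$ is contained in an algebraic group acting regularly on a birational model of $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{weil}, (2) implies (3). Since the members of an algebraic family have bounded degree, (3) implies (1).

We prove that (1) implies (2) by induction on $\dim X$, over all ground fields at once. Dimension zero is trivial. By the inductive hypothesis and Lemma~\ref{subfield}, (H) holds, and continues to hold after a change of ground field. By Lemma~\ref{periodic}, we may assume that $\Gamma$ has an element of infinite order. Pass to $\Q_p$ using Lemma~\ref{model}, and let $\mathfrak{a}$ be as in Proposition~\ref{lie}. After extending scalars to $\overline{\Q}_p$, Proposition~\ref{integration} shows that $\Gamma$ is bounded.
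\end{proof}

The next example shows that two natural variants of the theorem are false.

\begin{example}
The automorphisms $(x,y) \mapsto (x, y+f(x))$, for $f \in k[x]$, form an unbounded group of algebraic elements. So finite generation is needed.

The theorem also has no analogue for Lie algebras of rational vector fields. The fields $\partial_x$ and $x^{-2}\partial_y$ generate an infinite-dimensional Lie algebra. Each of its elements has the form $a\partial_x + f'(x)\partial_y$, with $f \in k[x^{-1}]$. Such a field generates the flow
$$(x,y) \mapsto \bigg(x+at, \ y + \frac{f(x+at)-f(x)}{a}\bigg),$$
where the fraction is read as $tf'(x)$ if $a = 0$, and this flow has bounded degree. \hfill $\Box$
\end{example}

\section{Triangularizable Groups} \label{tri-sect}

In this section $k$ is algebraically closed, and $R$ is a finitely generated commutative $k$-domain with fraction field $K$. A subset of $R$ is bounded if and only if it spans a finite-dimensional space, since the poles of its elements lie on finitely many divisors at infinity. So a subgroup of $\Aut_k(R)$ is bounded if and only if it is locally finite on $R$.

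\begin{corollary} \label{finite-cor}
Let $\Gamma \subseteq \Aut_k(R)$ be a finitely generated group, each of whose elements is triangularizable on $R$. Then $\Gamma$ is locally finite on $R$. Moreover, $\Gamma$ is triangularizable if and only if every element of $\, [\Gamma,\Gamma]$ is unipotent.
\end{corollary}

\begin{proof}
The first claim follows from Theorems~\ref{mesyan} and~\ref{main}. So $R$ is the union of a sequence of finite-dimensional $\Gamma$-modules. If $[\Gamma,\Gamma]$ consists of unipotent elements, then by Kolchin's theorem it acts trivially on their composition factors. These factors are therefore $1$-dimensional, and $\Gamma$ is triangularizable. Conversely, in a triangular group every element of the commutator subgroup has all diagonal entries equal to $1$, and so is unipotent.
\end{proof}

For unipotent groups, finite generation can be dropped.

\begin{corollary} \label{kolchin-cor}
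Let $\Gamma \subseteq \Aut_k(R)$ be any group of unipotent automorphisms. Then $\{g-1 \mid g \in \Gamma\}$ is strictly triangularizable on $R$.
\end{corollary}

\begin{proof}
By Corollary~\ref{finite-cor} and Kolchin's theorem, the closures of the finitely generated subgroups of $\Gamma$ form a directed family of connected unipotent algebraic groups $U$. The fields $K^U$ are closed, so one of them, $E = K^{U_0}$, is contained in all the others. Each $U$ acts $E$-linearly and locally finitely on $M = ER$, and $M^{U_0} = E$.

Choose an $E$-linear functional $\lambda$ on $M$ with $\lambda(1) = 1$. The map sending $f$ to the function $u \mapsto \lambda(uf)$ embeds $M$ in $E[U_0]$, since its kernel is a submodule without nonzero invariants. The dual of $E[U_0]$ is the completed enveloping algebra of $\Lie(U_0) \otimes E$. This ring is noetherian, because its associated graded ring is the enveloping algebra of a finite-dimensional Lie algebra. So $M$ is an artinian $U_0$-module.

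Thus, for any nonzero quotient $M'$ of $M$ by a $\Gamma$-invariant $E$-subspace, the space $M'^{U_0}$ is finite-dimensional over $E$. Its subspaces $M'^U$, for $U \supseteq U_0$, are nonzero and form a downward directed family. Hence $M'^\Gamma \neq 0$. By transfinite recursion, $\{g-1 \mid g \in \Gamma\}$ is strictly triangularizable on the $E$-space $M$. By Theorem~\ref{mesyan}, this set is topologically nilpotent on $M$, and hence on $R$. Applying that theorem again, over $k$, completes the proof.
\end{proof}

Our last application concerns connected groups of automorphisms, that is, groups in which each element is joined to the identity by an irreducible algebraic family. The idea of passing to a fixed power in the proof is from~\cite{PR}.

\begin{corollary} \label{nested-cor}
Suppose that $k$ is uncountable. Let $\F$ be an irreducible algebraic family of automorphisms of $R$ that contains the identity and generates a group of locally finite automorphisms. Then that group is a connected algebraic group. Consequently, every connected group of locally finite automorphisms of $R$ is a directed union of algebraic groups.
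\end{corollary}

\begin{proof}
Let $k_0$ be a countable algebraically closed field over which $R$ and $\F$ are defined. Call $w = a^{-1}b$ \emph{generic} if $(a,b) \in \F \times \F$ is generic over $k_0$. Such pairs are Zariski dense and are conjugate under $\Aut(k/k_0)$. So for generic $w$ the groups $A_w$ have the same number $c$ of components, and they send a fixed finite generating set of $R$ into one finite-dimensional space. Their Lie algebras therefore span a finite-dimensional space of derivations, which is spanned by those of finitely many $A_{w_1}, \dots, A_{w_m}$.

By Corollary~\ref{finite-cor}, the $w_i$ preserve a finite-dimensional subspace $V$ that generates $R$. For generic $w$, the space $V$ is invariant under $\Lie(A_w)$, and hence under $w^c$. By density, $(a^{-1}b)^c$ preserves $V$ for all $a, b \in \F$. Differentiating in $b$ at $b = a$ shows that all velocities of $\F$ at smooth points preserve $V$. So the morphism $a \mapsto a(V)$, from $\F$ to a Grassmannian, is constant. Hence $\F$ lies in the algebraic group of automorphisms of $R$ that preserve $V$. An irreducible family through the identity of an algebraic group generates a closed connected subgroup, which proves the first claim. The second follows by applying it to products of families.
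\end{proof}

\end{document}
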